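\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\can}{\Theta_{\mathrm{can}}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\gr}{\mathrm{gr}}

\begin{document}
\title{Cohomology of quiver moduli and functions on rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To an acyclic quiver and a dimension vector we attach the scheme of polynomial solutions of the exchange relations. For general primitive parameters, we prove that it is finite and that its Hilbert function lists the intersection Betti numbers of a moduli space of quiver representations. In the coprime case, its coordinate ring degenerates flatly to the cohomology ring. For the quivers of log Calabi--Yau surfaces, this scheme describes the moduli space of maximally tangent rational curves. We obtain direct proofs of the GW/Kronecker correspondence and of the correspondence between point configurations and plane curves.
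\end{abstract}

\maketitle

\section{Introduction}

In this paper, we explain why certain counts of rational curves agree with Euler characteristics of quiver moduli. The first such equalities, known as the GW/Kronecker correspondence, were found by Gross and Pandharipande \cite{GP} and refined by Reineke and Weist \cite{RW1}. In \cite{RW2}, Reineke and Weist found another one, relating plane curves with a point of maximal tangency to moduli spaces of point configurations. Bousseau \cite{B1,B2} unified these results and extended them to refined invariants, and Arg\"uz and Bousseau \cite{AB} extended the numerical correspondence to cluster varieties of any dimension. These proofs ultimately show that both sides obey the same recursion or wall-crossing formula. They do not relate the space of curves to the space of representations, and \cite{RW2} leaves open the problem of finding a direct geometric proof and the mechanism behind it.\\[1ex]
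Our main result, Theorem \ref{main}, provides this mechanism for all quivers without oriented cycles. A rational curve with a single point at infinity is described by monic polynomials, one for each vertex of the quiver, and the incidence conditions generate an ideal in their coefficients. We show that the leading terms of this ideal are precisely the relations among the Chern classes of the universal bundles on the quiver moduli space. Thus the cohomology ring is the associated graded of the ring of functions on the scheme of curves. When the moduli space is singular, the Hilbert function of the scheme of curves computes its intersection cohomology.\\[1ex]
Besides proving the numerical equalities of \cite[Corollary 9.1]{RW1} and \cite{RW2} without tropical geometry, this gives three new statements. Refined Donaldson--Thomas invariants are Hilbert functions of finite schemes of curves. For divisible curve classes, the integer Donaldson--Thomas invariants count birational curves, with no multiple cover corrections. Finally, the invariants for other stabilities count those curves which stay bounded in a degeneration, so that wall-crossing is the escape of curves to infinity.\\[1ex]
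Several ingredients have predecessors. Our equations are the vacuum, or Bethe, equations of the quiver gauge theory \cite{NS}. For toric varieties and quiver flag varieties, such equations present the small quantum cohomology \cite{Ba,GK}; we expect this in our coprime case as well, but neither use nor prove it. Our free resolution modifies the cellular resolution of graphic Lawrence ideals \cite{BPS,MS} by an additional variable which records the stability. The passage to anti-invariants goes back to \cite{ES}, and the classical relations which we deform are those of Franzen \cite{Fr}. For symmetric quivers, Donaldson--Thomas invariants were realized as Hilbert series by means of different point sets in \cite{RRT}, and a link between the two sides via Jeffrey--Kirwan residues is given in \cite{OS}. The idea of moving point conditions onto a conic is taken from \cite{B2}.\\[1ex]
Curves are counted with their scheme-theoretic multiplicities throughout. We do not treat quivers with oriented cycles, and thus not Kontsevich's numbers.\\[1ex]
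After defining the two kinds of curves and stating the results, we recall the necessary facts on quiver moduli in Section \ref{quiver}. Section \ref{tech} contains the resolution and the computation of its Hilbert series. The main results are derived in Section \ref{app}.

\subsection{Polynomial curves attached to a quiver}\label{poly}

Let $Q$ be a finite quiver without oriented cycles, and let $\bd\neq0$ be a dimension vector. Sums and products indexed by $i\to j$ run over arrows. We write
$$\nu(\be,\mathbf f)=\sum_{i\to j}e_if_j,\qquad \langle\be,\mathbf f\rangle=\sum_ie_if_i-\nu(\be,\mathbf f),\qquad|\be|=\sum_ie_i.$$
Let $\mathbb A_\bd$ be the affine space of tuples $(X_i)_{i\in Q_0}$ of monic polynomials
$$X_i(t)=\sum_{k=0}^{d_i}(-1)^kc_{i,k}t^{d_i-k},\qquad c_{i,0}=1,$$
normalized by $\sum_ic_{i,1}=0$. The normalization just fixes the translation of $t$. For $z\in(\CC^*)^{Q_0}$, we define the closed subscheme $\cC_\bd(z)\subset\mathbb A_\bd$ by the conditions
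\begin{equation}\label{exch}
X_i\ \mbox{ divides }\ \prod_{i\to j}X_j-z_i\prod_{k\to i}(-1)^{d_k}X_k\qquad(i\in Q_0),
\end{equation}
that is, by the vanishing of the remainders. Denoting the quotients by $X_i'$, these are the exchange relations which present the acyclic cluster algebra \cite{BFZ}. So $\cC_\bd(z)$ is a scheme of polynomial curves on a cluster variety.\\[1ex]
We give $c_{i,k}$ degree $k$, and filter $\cO(\cC_\bd(z))$ by the images of the polynomials of degree at most $k$. The associated graded ring is denoted by $\gr\,\cO(\cC_\bd(z))$.\\[1ex]
We will see that $\cC_\bd(z)$ is empty unless $z$ lies in
$$T_\bd=\{z\,:\,z^\bd=1\},\qquad\mbox{where }z^\be=\prod_iz_i^{e_i}.$$
We put
$$\varepsilon_z(\be)=(-1)^{\nu(\be,\bd-\be)}z^\be.$$
Write $\bd=g\bd_0$ with $\bd_0$ indivisible. We call $z\in T_\bd$ \emph{primitive} if $\varepsilon_z(\bd_0)$ is a primitive $g$-th root of unity. This selects $\varphi(g)$ of the $g$ components of $T_\bd$.\\[1ex]
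A stability is a linear form $\Theta$ on $\ZZ Q_0$ with integer values and $\Theta(\bd)=0$. Let $\Lambda_\Theta$ be the set of all $0\leq\be\leq\bd$ with $\Theta(\be)=0$. We say that
\begin{itemize}
\item $\bd$ is \emph{$\Theta$-coprime} if $\Lambda_\Theta=\{0,\bd\}$,
\item $\Theta$ is \emph{symmetric} if $\nu$ is symmetric on $\Lambda_\Theta$,
\item $z\in T_\bd$ is \emph{$\Theta$-generic} if $\varepsilon_z(\be)\neq1$ for all $\be\in\Lambda_\Theta\setminus\{0,\bd\}$.
\end{itemize}
A general primitive $z$ is $\Theta$-generic, because $z^\be$ is nonconstant on each component of $T_\bd$ if $\be$ is not proportional to $\bd$. The canonical stability is
$$\can(\be)=\nu(\be,\bd)-\nu(\bd,\be).$$
We denote by $M_\bd^\Theta$ the moduli space of $\Theta$-semistable representations of dimension vector $\bd$ if a stable one exists, and put $M_\bd^\Theta=\emptyset$ otherwise.

\subsection{Gromov--Witten invariants}\label{gw}

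Let $\gamma_1,\ldots,\gamma_l\in\ZZ^2$ be primitive vectors in an open half-plane, not all equal, and let $d_1,\ldots,d_l>0$. Write
$$\sum_id_i\gamma_i=-\ell\gamma_\out$$
with $\gamma_\out$ primitive and $\ell\geq1$. Take the toric surface whose rays are spanned by the $\gamma_i$ and $\gamma_\out$, and remove its torus fixed points. Blowing up distinct points $p_i$ on the toric divisors $D_{\gamma_i}$, we obtain a surface $Y$ with exceptional curves $E_i$.\\[1ex]
Following \cite[Section 5]{GPS}, let $\fM$ be the moduli space of genus zero stable maps to $Y$ relative to $D_\out$, with a single contact point of order $\ell$, which have degree $d_i$ on $E_i$ and degree zero on the strict transforms of the $D_{\gamma_i}$. It is proper of virtual dimension zero, and we denote its virtual degree by $N[\bd]$. The associated quiver has vertices $1,\ldots,l$ and $\max(\det(\gamma_i,\gamma_j),0)$ arrows from $i$ to $j$; it has no oriented cycles. The setting of \cite{RW1} is the case where the $\gamma_i$ take the two values $(-1,0)$ and $(0,-1)$.\\[1ex]
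We also use the numbers $N_{d,0}((d),\emptyset)$ and $N_{d,0}(\emptyset,(d))$ of \cite{FM}. They count rational plane curves of degree $d$ with contact of order $d$ to a line. In the first case the contact point is prescribed and the curves pass through $2d-1$ general points; in the second it is free and they pass through $2d$ general points. Finally, $M_{d,m}$ is the GIT quotient of $(\PP^{d-1})^m$ by $\mathrm{PGL}_d$ for the symmetric linearization.

\subsection{Main results}\label{results}

We call a stability $\Theta$ \emph{adapted} if it is symmetric and if $\can(\be)>0$ implies $\Theta(\be)>0$ for $0\leq\be\leq\bd$. Adapted stabilities always exist: take $C\can+\eta$ for a general stability $\eta$ and $C\gg0$.

\begin{thm}\label{main}
Let $Q$ be a quiver without oriented cycles and $\bd\neq0$ any dimension vector.
\begin{enumerate}
\item If $\Theta$ is adapted and $z$ is a general primitive parameter, then $\cC_\bd(z)$ is finite, and
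$$\dim\gr^k\cO(\cC_\bd(z))=\dim\mathrm{IH}^{2k}(M_\bd^\Theta)\qquad\mbox{for all }k.$$
\item If $\can$ is symmetric, this holds for $\Theta=\can$ and every $\can$-generic $z$.
\item If $\bd$ is $\can$-coprime, then for every $z\in T_\bd$ there is an isomorphism of graded rings
$$\gr\,\cO(\cC_\bd(z))\simeq H^{2*}(M_\bd^{\can},\CC)$$
sending $c_{i,k}$ to the $k$-th Chern class of the normalized universal bundle $\mathcal V_i$.
\end{enumerate}
\end{thm}

The odd intersection cohomology vanishes, so $\cC_\bd(z)$ has length $\chi_{\mathrm{IC}}(M_\bd^\Theta)$. Other stabilities are seen by degenerating the parameters. We write $s^\Theta z=(s^{\Theta_i}z_i)_i$.

\begin{thm}\label{limit}
Let $\Theta$ be any symmetric stability, and let $z$ be $\Theta$-generic. Then the flat limit of $\cC_\bd(s^\Theta z)$ in $\mathbb A_\bd$ for $s\to0$ is the spectrum of a finite-dimensional graded quotient $A$ of $\cO(\mathbb A_\bd)$, and
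$$\dim A^k=\dim\mathrm{IH}^{2k}(M_\bd^\Theta)\qquad\mbox{for all }k.$$
If $\bd$ is $\Theta$-coprime, then $c_{i,k}\mapsto c_k(\mathcal V_i)$ identifies $A$ with $H^{2*}(M_\bd^\Theta,\CC)$.
\end{thm}

For surfaces, $\can$ is always symmetric, and we obtain the following.

\begin{thm}\label{surf}
In the setting of Section \ref{gw}, put $M=M_\bd^{\can}$. The contact points with $D_\out$ lie in a set of $\ell$ points $p$, so that $\fM=\coprod_p\fM_p$.
\begin{enumerate}
\item Suppose that the $p_i$ are general. For $\ell\varphi(g)/g$ of the points $p$, the space $\fM_p$ is the quotient of $\cC_\bd(z)$, for a $\can$-generic $z$, by a free action of the group $\mu_\ell$ of $\ell$-th roots of unity. It is a finite scheme of length $\chi_{\mathrm{IC}}(M)/\ell$, all of whose points are maps from $\PP^1$ which are birational onto their image.
\item If $\bd$ is indivisible, then $N[\bd]=\chi_{\mathrm{IC}}(M)$.
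\item If $\ell=1$, then for all choices of the $p_i$ we have $\fM\simeq\cC_\bd(z)$ for some $z\in T_\bd$, and $\gr\,\cO(\fM)\simeq H^{2*}(M,\CC)$.
\end{enumerate}
\end{thm}

For divisible $\bd$, the integers $\chi_{\mathrm{IC}}(M)$ were previously related to curves through multiple cover formulas \cite[Section 8.5]{B1}. The first statement makes them counts of actual curves, in analogy with Takahashi's conjecture for a plane cubic \cite{B3}.

\begin{thm}\label{conic}
Let $0<d<m$, and let $P_1,\ldots,P_m$ be distinct points on the conic $xy=1$. Let $Z$ be the scheme of tuples $(x(t),y(t),t_1,\ldots,t_m)$, up to affine reparametrization of $t$, where $x$ and $y$ are polynomials of degrees $d$ and $m-d$, and $(x(t_k),y(t_k))=P_k$ for all $k$.
\begin{enumerate}
\item If $d$ and $m$ are coprime, then $Z\simeq\cC_\bd(z)$ for the $m$-subspace quiver, and $\gr\,\cO(Z)\simeq H^{2*}(M_{d,m},\CC)$.
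\item If $m=2d-1$, the length of $Z$ is $N_{d,0}((d),\emptyset)$. Hence this number equals $\chi(M_{d,2d-1})$.
\item If $m=2d$ and the $P_k$ are general on the conic, the length of $Z$ equals both $N_{d,0}(\emptyset,(d))$ and $\chi_{\mathrm{IC}}(M_{d,2d})$.
\end{enumerate}
\end{thm}

\begin{rem}
By \cite{FS,B1,B2}, the Poincar\'e polynomials in Theorems \ref{surf} and \ref{conic} encode Block--G\"ottsche counts and higher genus Gromov--Witten invariants. Our results read these refinements off the genus zero curves alone. For example, the scheme of $7$ cubics in Theorem \ref{conic}(2) has Hilbert function $1,5,1$.
\end{rem}

To illustrate the role of primitivity, take the Kronecker quiver with three arrows and $\bd=(2,2)$, so that $M_\bd^{\can}\simeq\PP^5$. For the primitive parameter $z=(1,1)$, the solutions of (\ref{exch}) are
$$X_1=t^2-\tfrac c2t+\tfrac{c^2}4,\qquad X_2=t^2+\tfrac c2t+\tfrac{c^2}4,\qquad c^6=-8,$$
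and the associated graded ring is $\CC[c]/(c^6)$. For $z=(1,-1)$, we find instead the infinite family $X_1=t^2+c$, $X_2=t^2+c+1$.

\section{Quiver moduli methods}\label{quiver}

We need two known results about quiver moduli.

\subsection{Tautological classes}\label{taut}

A representation of dimension vector $\bd$ is $\Theta$-semistable if $\Theta(\be)\leq0$ for the dimension vector $\be$ of every subrepresentation. It is stable if the inequality is strict for $\be\neq0,\bd$. If $\bd$ is $\Theta$-coprime, then $M_\bd^\Theta$ is smooth and projective and carries a universal representation $(\mathcal V_i)_i$. By King and Walter \cite[Theorem 3]{KW}, its cohomology is generated by the Chern classes of the $\mathcal V_i$. We normalize these classes by subtracting from every Chern root the mean of all $|\bd|$ Chern roots. The normalized classes satisfy $\sum_ic_1(\mathcal V_i)=0$, and they still generate, since one may first twist the $\mathcal V_i$ by a line bundle to make an integral combination $\sum_ia_ic_1(\mathcal V_i)$ with $\sum_ia_id_i=1$ vanish.

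\subsection{Donaldson--Thomas invariants}\label{dt}

Let $\Theta$ be symmetric. We use the variable $v=q^{-1}$, where $q$ is the Lefschetz motive. For a sequence $\be^*=(\be^1,\ldots,\be^r)$ of nonzero dimension vectors with sum $\be$, put
$$\Phi(\be^*)=v^{\frac12\langle\be,\be\rangle-\sum_{k<l}\langle\be^k,\be^l\rangle}\prod_{k=1}^r\prod_{i\in Q_0}\prod_{j=1}^{e_i^k}(1-v^j)^{-1}.$$
For $0\neq\be\in\Lambda_\Theta$, put
$$b_\be=(-1)^{\langle\be,\be\rangle}\sum_{\be^*}(-1)^{r-1}\Phi(\be^*),$$
where $\be^*$ runs over the sequences with sum $\be$ and $\Theta(\be^1+\ldots+\be^k)>0$ for $1\leq k<r$. By the resolved Harder--Narasimhan recursion \cite{R}, this is the normalized motive of the stack of semistable representations. The Donaldson--Thomas invariant is defined by the plethystic logarithm of the generating series of the $b_\be$; see \cite[Section 2.4]{RW2}. Explicitly,
\begin{equation}\label{dtdef}
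\frac{\mathrm{DT}_\bd^\Theta}{v^{\frac12}-v^{-\frac12}}=\sum_{k\mid\bd}\frac{\mu(k)}k\,\psi_k\Big(\sum_{p\geq1}\frac{(-1)^{p-1}}p\sum_{\be^1+\ldots+\be^p=\bd/k}b_{\be^1}\cdots b_{\be^p}\Big).
\end{equation}
Here $\mu$ is the M\"obius function, $\psi_k$ substitutes $v^{k/2}$ for $v^{1/2}$, and the $\be^i$ are nonzero elements of $\Lambda_\Theta$. The theorem of Meinhardt and Reineke \cite[Theorem 1.1]{MR}, combined with Poincar\'e duality, states that
\begin{equation}\label{mr}
\sum_i\dim\mathrm{IH}^i(M_\bd^\Theta)(-v^{\frac12})^i=(-v^{\frac12})^{1-\langle\bd,\bd\rangle}\,\mathrm{DT}_\bd^\Theta.
\end{equation}
In \cite{MR}, symmetry is assumed on all dimension vectors of slope zero. We reduce to this case by a small real perturbation of $\Theta$ whose rational kernel is spanned by $\Lambda_\Theta$. It changes no sign $\Theta(\be)$ with $\be\leq\bd$, and hence neither side of (\ref{mr}). In the coprime case, (\ref{mr}) is the formula for the Betti numbers from \cite{R}.

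\section{Techniques for polynomial curves}\label{tech}

Throughout this section, we fix a stability $\Theta$ and $z\in T_\bd$. We put $n=|\bd|$ and assume $n\geq2$, the case $n=1$ being trivial.

\subsection{Ordering the roots}

Let $I$ be a set consisting of $d_i$ elements of colour $i$ for every vertex $i$, and let $W=\prod_iS_{d_i}$ be its group of colour-preserving permutations. A subset $S\subset I$ has a dimension vector, which gives a meaning to $\Theta(S)$, $z^S$ and $\nu(S,S')$. We put
$$R=\CC[x_a:a\in I]/(\textstyle\sum_ax_a).$$
Writing $X_i=\prod_a(t-x_a)$, with $a$ of colour $i$, identifies $\cO(\mathbb A_\bd)$ with $R^W$. The anti-invariants of $W$ are $R^\sgn=\Delta R^W$, where $\Delta$ is the product of the Vandermonde determinants of all colours. For $a\neq b$ and $S\subset I$, we put
$$y_{ab}=(x_a-x_b)^{\nu(\{a\},\{b\})},\qquad y_S=\prod_{a\in S,\ b\notin S}y_{ab}.$$
If $a$ has colour $i$, the value at $t=x_a$ of the polynomial on the right of (\ref{exch}) is $y_{\{a\}}-z_iy_{I\setminus\{a\}}$.

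\begin{lem}\label{units}
Let $B$ be a commutative $\CC$-algebra. Suppose that elements $x_a\in B$ and units $w_a\in B$ satisfy $y_{\{a\}}=w_ay_{I\setminus\{a\}}$ for all $a\in I$. Then all $y_{ab}$ are units, and
$$y_S=\Big(\prod_{a\in S}w_a\Big)y_{S^c}\qquad\mbox{for all }S\subset I.$$
\end{lem}

Fix a maximal ideal of $B$, and draw an edge from $a$ to $b$ if it contains $y_{ab}$. By the equations, every element of $I$ with an incoming edge has an outgoing one. So if there is any edge, there is an oriented cycle, and it projects to an oriented cycle in $Q$. This is impossible, so the $y_{ab}$ are units. Multiplying the equations for $a\in S$ and cancelling the $y_{ab}$ with $a,b\in S$ proves the lemma.\\[1ex]
Monic polynomials split after a faithfully flat base change. Thus, for any solution of (\ref{exch}) over any base, the polynomials at adjacent vertices are coprime, and $z^\bd=1$.\\[1ex]
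Let $J\subset R[s]$ be the ideal generated by the elements
$$g_S=y_S-z^Ss^{\Theta(S)}y_{S^c}\qquad(\emptyset\neq S\subsetneq I,\ \Theta(S)\geq0),$$
and let $\cI=\{f\in R^W[s]:\Delta f\in J\}$. Multiplication by $\Delta$ gives an isomorphism
\begin{equation}\label{anti}
R^W[s]/\cI\simeq(R[s]/J)^\sgn.
\end{equation}

\begin{lem}\label{ideal}
Over $s\neq0$, the ideal $\cI$ defines the family $\cC_\bd(s^\Theta z)$.
\end{lem}

We invert $s$. Then $g_S$ is defined for all $S$, and $g_{S^c}$ is a unit multiple of $g_S$. By Lemma \ref{units}, the $g_{\{a\}}$ generate $J$. Let $r_i(t)=\sum_{k<d_i}r_{i,k}t^k$ be the remainder in (\ref{exch}) for the parameter $s^\Theta z$. The family is defined by the ideal $\mathcal E$ of $R^W[s^{\pm1}]$ generated by the $r_{i,k}$, and $g_{\{a\}}=r_i(x_a)$ for $a$ of colour $i$. Cramer's rule gives $\Delta r_{i,k}\in J$, thus $\mathcal E\subset\cI$. Conversely, an anti-invariant element of $J$ is a sum of antisymmetrizations of elements $h\,r_i(x_a)$. Since the $r_{i,k}$ are invariant, it lies in $\Delta\mathcal E$. This proves the lemma.\\[1ex]
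We denote by $J_0\subset R$ the ideal obtained from $J$ by setting $s=0$.

\begin{lem}\label{support}
If $\Theta$ is symmetric and $z$ is $\Theta$-generic, then $J_0$ has no zero other than the origin.
\end{lem}

Suppose that $x\neq0$ is a zero. Its level sets form a partition $I=S_1\sqcup\ldots\sqcup S_r$ with $r\geq2$, and neither $y_{S_k}$ nor $y_{S_k^c}$ vanishes at $x$. Since $y_S\in J_0$ for $\Theta(S)>0$, we have $\Theta(S_k)=0$ for all $k$. By symmetry, $\nu(S_1,S_k)=\nu(S_k,S_1)$, so that
$$y_{S_1}(x)=(-1)^{\nu(S_1,S_1^c)}y_{S_1^c}(x).$$
The equation $g_{S_1}(x)=0$ now reads $\varepsilon_z(S_1)=1$, a contradiction.

\subsection{A free resolution}\label{res}

We first replace the $y_{ab}$ by independent variables. Let
$$U=\CC[s,Y_{ab}:a\neq b],$$
and define $Y_S$ in the same way as $y_S$. Consider the lattice $L=\ZZ^I/\ZZ\mathbf 1_I$, where $\mathbf 1_S$ is the indicator function of $S$. Then $\Theta$ is a linear form on $L$, and $\lambda\mapsto z^\lambda$ is a character of $L$.\\[1ex]
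The hyperplanes $\lambda_a-\lambda_b=k$, for $k\in\ZZ$, cut $L\otimes\mathbb R$ into the affine Coxeter complex of type $A_{n-1}$. This is a triangulation of dimension $n-1$ with vertex set $L$. Its simplices containing $0$ are
$$[S_1,\ldots,S_r]=(0,\ \mathbf 1_{S_1},\ \mathbf 1_{S_1\cup S_2},\ \ldots,\ \mathbf 1_{S_1\cup\ldots\cup S_{r-1}}),$$
indexed by the ordered set partitions of $I$, and we orient them by this order of the vertices. To $\lambda\in L$ we attach the Laurent monomial
$$m_\lambda=s^{-\Theta(\lambda)}\prod_{a\neq b}Y_{ab}^{\lambda_a-\lambda_b}.$$
To a simplex $\sigma$ we attach the least common multiple $m_\sigma$ of the monomials of its vertices, formed by taking the maximum of each exponent.\\[1ex]
Let $\widetilde F$ be the free $U$-module on the oriented simplices, with the differential
$$\partial\sigma=\sum_\tau\pm\frac{m_\sigma}{m_\tau}\,\tau,$$
where $\tau$ runs over the facets of $\sigma$ with their simplicial signs. Since $m_{\sigma+\lambda}=m_\lambda m_\sigma$, translations commute with $\partial$. Let $F$ be the quotient of $\widetilde F$ by the relations
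$$\sigma+\lambda=z^\lambda\sigma\qquad(\lambda\in L).$$
It is a $W$-equivariant complex $F_{n-1}\to\ldots\to F_0=U$ of free $U$-modules of finite rank.

\begin{pro}\label{resolution}
The complex $F$ is a resolution of the quotient of $U$ by the elements $Y_S-z^Ss^{\Theta(S)}Y_{S^c}$, for $\emptyset\neq S\subsetneq I$ with $\Theta(S)\geq0$.
\end{pro}

We first show that $\widetilde F$ resolves the module $N=\sum_\lambda Um_\lambda$ of Laurent polynomials. Give $\sigma$ the multidegree $m_\sigma$, and fix a monomial $m=s^c\prod Y_{ab}^{c_{ab}}$. If $m\notin N$, then $\widetilde F$ vanishes in multidegree $m$. Otherwise, its part of multidegree $m$ is the chain complex of the full subcomplex $K$ on the lattice points of $P\cap H$, where
$$P=\{\lambda:\lambda_a-\lambda_b\leq c_{ab}\mbox{ for all }a\neq b\},\qquad H=\{\lambda:-\Theta(\lambda)\leq c\}.$$
The set $P$ is convex and a union of simplices. A point of $P\cap H$ lies in the relative interior of a simplex of $P$, and at least one vertex of this simplex lies in $H$. Setting the barycentric coordinates at the vertices outside $H$ to zero and renormalizing defines a retraction of $P\cap H$ onto $K$. The straight-line homotopy to it stays in the convex set $P\cap H$. Hence $K$ is contractible, and $\widetilde F\to N\to0$ is exact.\\[1ex]
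The lattice $L$ acts on $N$ by multiplication with the $m_\lambda$, and it permutes both the simplices and the monomials freely. So we have a bounded exact complex of free $\CC[L]$-modules, which stays exact after tensoring with the character $z$. Thus $F$ is exact in positive degrees. Every edge is a translate of some $[S,S^c]$ with $\Theta(S)\geq0$. The monomial of this edge is $Y_S$, and its boundary in $F_0$ is $z^Ss^{\Theta(S)}Y_{S^c}-Y_S$. This proves the proposition.\\[1ex]
Substituting $y_{ab}$ for $Y_{ab}$, we obtain a complex $F^s$ of free $R[s]$-modules with $H_0(F^s)=R[s]/J$. We put $F^0=F^s/sF^s$.

\begin{pro}\label{flat}
Suppose that $J_0$ has no zero other than the origin. Then $F^0$ is a resolution of $R/J_0$, and $R^W[s]/\cI$ has no $s$-torsion.
\end{pro}

Away from the support of $H_0(F)$, the complex $F$ is locally split exact. Therefore the homology of $F^0$ is supported on the zero set of $J_0$, and so has finite length. The complex $F^0$ has length $n-1$, which is the depth of $R$ at the origin. The acyclicity lemma of Peskine and Szpiro \cite[Lemma 20.11]{E} states that a complex of free modules over a local ring, of length at most the depth of the ring and with homology of finite length, is exact in positive degrees. This proves the first claim. The exact sequence
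$$0=H_1(F^0)\longrightarrow R[s]/J\stackrel s\longrightarrow R[s]/J$$
and (\ref{anti}) prove the second.

\subsection{The Hilbert series}\label{hilb}

Suppose that $\Theta$ is symmetric or equal to $\can$. In both cases, $\nu(S,S^c)=\nu(S^c,S)$ whenever $\Theta(S)=0$.\\[1ex]
We call $[S_1,\ldots,S_r]$ \emph{admissible} if $\Theta(S_1\cup\ldots\cup S_j)\geq0$ for all $j$. An index $1\leq j\leq r$ for which equality holds is a \emph{return}. We use the same words for sequences of dimension vectors. Every simplex has an admissible translate, obtained by moving to $0$ a vertex at which $\Theta$ is minimal. Two admissible simplices are translates of each other if and only if they differ by a cyclic rotation of the blocks at a return.\\[1ex]
The monomial of an admissible simplex is the product of all $Y_{ab}$ such that $a$ lies in an earlier block than $b$. We give the simplex the degree
\begin{equation}\label{degree}
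\deg[S_1,\ldots,S_r]=\sum_{k<l}\nu(S_k,S_l),
\end{equation}
which is the degree of the image of this monomial in $R$. Rotation at a return does not change it. This makes $F^0$ a complex of graded modules. Indeed, a facet $\tau$ of $\sigma$ contributes to the differential of $F^0$ only if it contains a vertex at which $\Theta$ is minimal on $\sigma$, and after moving this vertex to $0$, both $\sigma$ and $\tau$ are admissible.

\begin{pro}\label{euler}
If $\Theta$ is symmetric and $z$ is $\Theta$-generic, the alternating sum $E(v)$ of the Hilbert series of the $(F^0_r)^\sgn$ equals
$$E(v)=v^{\deg\Delta}(-v^{\frac12})^{1-\langle\bd,\bd\rangle}\,\mathrm{DT}_\bd^\Theta.$$
\end{pro}

We extend scalars to $\widehat R=\CC[x_a:a\in I]$, which divides $E(v)$ by $1-v$. Let $G_p$ be the free graded $\widehat R$-module on the admissible simplices with exactly $p$ returns. If $j$ is the first return of $[S_1,\ldots,S_r]$, the defining relations of $F$ identify this simplex with
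$$\rho[S_1,\ldots,S_r]=(-1)^{j(r-j)}z^{S_1\cup\ldots\cup S_j}[S_{j+1},\ldots,S_r,S_1,\ldots,S_j].$$
The operator $\rho$ on $G_p$ is $\widehat R$-linear, commutes with $W$ and satisfies $\rho^p=1$. The module $F^0\otimes_R\widehat R$ is the sum over $p$ of the $\rho$-coinvariants of the $G_p$. Hence
\begin{equation}\label{average}
\frac{E(v)}{1-v}=\sum_{p\geq1}\frac1p\sum_{h=0}^{p-1}\mathrm{str}(\rho^h\,|\,G_p^\sgn),
\end{equation}
where $\mathrm{str}$ is the graded trace, taken with the sign $(-1)^{r-1}$ on simplices with $r$ blocks.\\[1ex]
The space $G_p^\sgn$ is a direct sum of spaces $V(\bd^*)$, one for each admissible sequence $\bd^*$ with sum $\bd$ and $p$ returns. Choosing one simplex $[S_1,\ldots,S_r]$ of type $\bd^*$ and taking its coefficient identifies $V(\bd^*)$ with the polynomials which are anti-invariant under the stabilizer of this simplex, shifted by the degree (\ref{degree}). We define $V(\be^*)$ in the same way for a sequence with any sum $\be$. Put
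$$\kappa(\be)=\tfrac12(|\be|-\nu(\be,\be)).$$
The anti-invariant polynomials in $e$ variables have Hilbert series $v^{\binom e2}\prod_{j\leq e}(1-v^j)^{-1}$. Together with $\binom{e+f}2=\binom e2+\binom f2+ef$, this shows that
\begin{equation}\label{V}
V(\be^*)\ \mbox{ has Hilbert series }\ v^{-\kappa(\be)}\Phi(\be^*).
\end{equation}

Now suppose that $h$ has order $k$ in $\ZZ/p$. Write $p=kp'$ and $h=up'$, where $u$ is a unit modulo $k$. The only summands preserved by $\rho^h$ are those for which $\bd^*$ is the $k$-fold repetition of an admissible sequence $\be^*=(\be^1,\ldots,\be^j)$ with sum $\be=\bd/k$ and $p'$ returns. Fix such a summand and a simplex $\sigma=[S_1,\ldots,S_{kj}]$ of this type. Choose $w\in W$ with $w^k=1$ and $w(S_i)=S_{i+uj}$, the indices being read modulo $kj$. The rotation of the blocks is a product of $j$ cycles of length $k$, so
$$\rho^h\sigma=(-1)^{j(k-1)}z^{u\be}\,w\sigma.$$
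On coefficients of $\sigma$ in anti-invariant elements, $\rho^h$ therefore acts as
$$(-1)^{j(k-1)}z^{u\be}\,\sgn(w)\,w^{-1},\qquad\sgn(w)=(-1)^{(k-1)|\be|}.$$
As a graded space, $V(\bd^*)$ is $V(\be^*)^{\otimes k}$ shifted by $\binom k2\nu(\be,\be)$, and $w^{-1}$ permutes the tensor factors by a $k$-cycle. The graded trace of such a permutation is $\psi_k$ of the Hilbert series of one factor. We have
$$k\kappa(\be)-\tbinom k2\nu(\be,\be)=\kappa(\bd),\qquad(-1)^{kj-1}(-1)^{j(k-1)}=(-1)^{j-1}.$$
Using (\ref{V}), we conclude that
\begin{equation}\label{trace}
v^{\kappa(\bd)}\,\mathrm{str}(\rho^{up'}\,|\,G_{kp'}^\sgn)=(-1)^{(k-1)|\be|}z^{u\be}\,\psi_k\Big(\sum_{\be^*}(-1)^{j-1}\Phi(\be^*)\Big).
\end{equation}

We cut $\be^*$ at its returns. Since the Euler form is symmetric on $\Lambda_\Theta$, both $\Phi$ and the sign $(-1)^{\langle\be,\be\rangle}$ are multiplicative with respect to the pieces. The sum over $\be^*$ in (\ref{trace}) thus equals
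$$(-1)^{\langle\be,\be\rangle}(-1)^{p'-1}\sum_{\mathbf f^1+\ldots+\mathbf f^{p'}=\be}b_{\mathbf f^1}\cdots b_{\mathbf f^{p'}}.$$
Next, $\varepsilon_z(\be)=(-1)^{(k-1)\nu(\be,\be)}z^\be$, and $\varepsilon_z(i\be)=\varepsilon_z(\be)^i$ for all $i$. By genericity, $\varepsilon_z(\be)$ is a primitive $k$-th root of unity. The primitive $k$-th roots of unity sum to $\mu(k)$, and $u$ is odd if $k$ is even. Therefore
$$\sum_{u\in(\ZZ/k)^*}z^{u\be}=(-1)^{(k-1)\nu(\be,\be)}\mu(k).$$
Since $|\be|+\nu(\be,\be)\equiv\langle\be,\be\rangle$ modulo $2$, the signs depending on $\be$ multiply to $(-1)^{k\langle\be,\be\rangle}=(-1)^{\langle\bd,\bd\rangle}$. Inserting all this into (\ref{average}) and comparing with (\ref{dtdef}), we find
$$v^{\kappa(\bd)}\frac{E(v)}{1-v}=(-1)^{\langle\bd,\bd\rangle}\frac{\mathrm{DT}_\bd^\Theta}{v^{\frac12}-v^{-\frac12}}.$$
As $\kappa(\bd)+\deg\Delta=\frac12\langle\bd,\bd\rangle$, this is the claimed formula.

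\section{Applications and proofs of the main results}\label{app}

\subsection{Flat limits}\label{pflimit}

We prove Theorem \ref{limit}. By Lemma \ref{ideal}, Lemma \ref{support} and Proposition \ref{flat}, the ideal $\cI$ defines the scheme-theoretic closure of the family $\cC_\bd(s^\Theta z)$. So the flat limit is the spectrum of
$$A=R^W[s]/(\cI,s).$$
By (\ref{anti}), multiplication by $\Delta$ identifies $A$ with $(R/J_0)^\sgn$. This is a finite-dimensional graded space, and it is resolved by $(F^0)^\sgn$. Proposition \ref{euler} and (\ref{mr}) give
$$\sum_k\dim A^k\,v^k=\sum_i\dim\mathrm{IH}^i(M_\bd^\Theta)(-v^{\frac12})^i.$$
This proves the first claim, as well as the vanishing of odd intersection cohomology.\\[1ex]
Now let $\bd$ be $\Theta$-coprime, and put $M=M_\bd^\Theta$. The normalized Chern classes define a surjection $R^W\to H^*(M,\CC)$. Let $\pi:\mathrm{Fl}\to M$ be the fibre product of the complete flag bundles of the $\mathcal V_i$, so that
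$$H^*(\mathrm{Fl},\CC)=H^*(M,\CC)\otimes_{R^W}R.$$
The ideal $J_0$ is generated by the $y_S$ with $\Theta(S)>0$. Given such a set $S$, with dimension vector $\be$, let $\mathcal U_i\subset\pi^*\mathcal V_i$ be the tautological subbundle of rank $e_i$. The arrows define a section of
$$\bigoplus_{i\to j}\mathrm{Hom}(\mathcal U_i,\pi^*\mathcal V_j/\mathcal U_j),$$
which vanishes nowhere, by semistability. Its top Chern class is therefore zero. Up to sign and the action of $W$, this class is $y_S$. So $J_0$ maps to zero in $H^*(\mathrm{Fl},\CC)$.\\[1ex]
If $f\in R^W$ vanishes in $A$, then $\Delta f\in J_0$, and thus $0=\pi_*(\Delta f)=\pm|W|f$ in $H^*(M,\CC)$. We obtain a surjection $A\to H^*(M,\CC)$ between spaces of the same dimension, which finishes the proof.

\subsection{The canonical stability}

We prove Theorem \ref{main}. To indicate the stability and the parameter, we write $J_0(\Theta,z)$.\\[1ex]
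We have $\deg y_S-\deg y_{S^c}=\can(S)$. So for the canonical stability, $J$ and $\cI$ are homogeneous if $s$ has degree one. Suppose that $J_0(\can,z)$ has no zero other than the origin. Then $\cI$ is saturated with respect to $s$ by Proposition \ref{flat}. It is therefore the homogenization of its specialization at $s=1$, which is the ideal of $\cC_\bd(z)$ by Lemma \ref{ideal}. This gives
\begin{equation}\label{rees}
\gr\,\cO(\cC_\bd(z))=R^W[s]/(\cI,s).
\end{equation}
Parts (2) and (3) now follow from Lemma \ref{support} and Section \ref{pflimit}.\\[1ex]
For part (1), let $\Theta$ be adapted, and choose a $\Theta$-generic point $z_0$ in a given primitive component of $T_\bd$. Consider the family, parametrized by $s\in\CC$, of homogeneous ideals of $R$ generated by
$$y_S\quad(\can(S)>0),\qquad y_S-z_0^Ss^{\Theta(S)}y_{S^c}\quad(\can(S)=0,\ \Theta(S)\geq0).$$
Its member at $s=0$ is $J_0(\Theta,z_0)$, and its member at $s\neq0$ is $J_0(\can,s^\Theta z_0)$. Having no zero in projective space is an open condition. By Lemma \ref{support}, it holds at $s=0$, hence for some $s\neq0$, and hence for $J_0(\can,z)$ with $z$ general in the component.\\[1ex]
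We take such a $z$ which is also $\Theta$-generic. Then (\ref{rees}) holds, and by Proposition \ref{flat} its Hilbert series is $v^{-\deg\Delta}E(v)$, with $E(v)$ formed for $\can$. Every $\Theta$-admissible simplex is $\can$-admissible: if $\can(S)<0$, then $\can(S^c)>0$, so $\Theta(S^c)>0$ and $\Theta(S)<0$. Thus the terms of the complexes $F^0$ for $\can$ and for $\Theta$ agree as graded $W$-modules, and they give the same series $E(v)$. Proposition \ref{euler} and (\ref{mr}), applied to $\Theta$, prove part (1).

\subsection{Application to log Calabi--Yau surfaces}

We prove Theorem \ref{surf}. Writing $\gamma(\be)=\sum_ie_i\gamma_i$, we have
$$\nu(\be,\mathbf f)-\nu(\mathbf f,\be)=\det(\gamma(\be),\gamma(\mathbf f)).$$
So $\be\leq\bd$ lies in $\Lambda_{\can}$ if and only if $\gamma(\be)=-\ell_\be\gamma_\out$ for an integer $\ell_\be\geq0$. In particular, $\can$ is symmetric, and $\bd$ is $\can$-coprime if $\ell=1$.\\[1ex]
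Let $\chi_\gamma$ be the character $\det(\gamma,-)$ of the torus $\mathbb T=\ZZ^2\otimes\CC^*$. It identifies $D_\gamma$ with $\CC^*$, and we regard the $p_i$ and the points $p\in D_\out$ as numbers. Given $p$, we choose $c\in\mathbb T$ with $\chi_{\gamma_\out}(c)=p$ and put
$$z_i=\eta_i\,p_i/\chi_{\gamma_i}(c),\qquad\eta_i=\prod_{k\to i}(-1)^{d_k}.$$
Then
\begin{equation}\label{period}
z^\be=p^{\ell_\be}\prod_i(\eta_ip_i)^{e_i}\qquad(\be\in\Lambda_{\can}).
\end{equation}

We first describe the families $f$ in $\fM$ with domain $\PP^1$ and unexpanded target. Working locally on the base, we place the contact point at $t=\infty$. The map avoids the strict transforms of the $D_{\gamma_i}$, and $f^*E_i$ is the divisor of a monic polynomial $X_i$ of degree $d_i$. The divisors of the characters of $\mathbb T$ then show that
$$f(t)=c'\prod_iX_i(t)^{\gamma_i}$$
for a point $c'$ of $\mathbb T$ over the base. The contact point is $\chi_{\gamma_\out}(c')$, and
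$$\chi_{\gamma_i}(f)=\chi_{\gamma_i}(c')\prod_{i\to j}X_j\Big/\prod_{k\to i}X_k.$$
Let $u$ be a local equation of $D_{\gamma_i}$. Near $E_i$, the complement of the strict transform is given by $\chi_{\gamma_i}-p_i=uu'$. So the formula for $f$ defines such a map to $Y$ if and only if the $X_i$ are pairwise coprime and $\chi_{\gamma_i}(f)\equiv p_i$ modulo $X_i$ for all $i$.\\[1ex]
For $c'=c$, these conditions are equivalent to (\ref{exch}). Indeed, (\ref{exch}) implies coprimality, by Lemma \ref{units} if $\gamma_i\neq\gamma_j$, and because $p_i\neq p_j$ if $\gamma_i=\gamma_j$. Lemma \ref{units} and (\ref{period}) also show that the $\ell$-th power of the contact point is a fixed constant, so the contact point is locally constant on the base. Rescaling $t$ multiplies $c'$ by the $\ell$-th power of the one-parameter subgroup $\gamma_\out$. It thus acts transitively, with stabilizer $\mu_\ell$, on the $c'$ with a given contact point. Hence the open substack of $\fM$ which we are describing is the disjoint union of the stacks $[\cC_\bd(z)/\mu_\ell]$, over the $\ell$ points $p$ with $z^\bd=1$.\\[1ex]
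The same argument applies to a map from $\PP^1$ with degrees $\be\in\Lambda_{\can}$ and a single contact point $p$. The signs $\eta_i$ are then formed with $\be$, and the resulting condition is
\begin{equation}\label{sub}
z^\be(-1)^{\nu(\bd-\be,\be)}=\varepsilon_z(\be)=1.
\end{equation}

Now let $f$ be any point of $\fM$, with contact point $p$. The boundary divisors of $Y$ are affine, so no component of the domain maps onto one of them, and the components in the expansion of the target lie in fibres over $D_\out$. Let $C_\infty$ be the preimage of $D_\out$ and of the expansion. By predeformability, each connected component of $C_\infty$ reaches the last level, and so contains the relative marked point. Therefore $C_\infty$ is connected and lies over $p$.\\[1ex]
Consider the noncontracted components outside $C_\infty$. Their degrees on the strict transforms of the $D_{\gamma_i}$ are nonnegative with sum zero, so they avoid these divisors. In particular, none of them maps onto an $E_i$. If such a component has degrees $e_i$ on the $E_i$ and $\ell'$ on $D_\out$, then $\be\neq0$ and $\gamma(\be)=-\ell'\gamma_\out$. The half-plane condition gives $\ell'>0$. So the component meets $C_\infty$, and it does so in exactly one point, because the domain is a tree. Thus (\ref{sub}) holds for each of these vectors $\be$. They sum to $\bd$, and the product of their equations (\ref{sub}) is $z^\bd=1$, by symmetry. This gives the decomposition $\fM=\coprod_p\fM_p$.\\[1ex]
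Suppose that $z$ is $\can$-generic. Then (\ref{sub}) leaves only one such component, and stability excludes contracted components and expansions. The map is birational onto its image, since the image of a $k$-fold cover would satisfy (\ref{sub}) with $\be=\bd/k$. In particular, it has no automorphisms. So $\mu_\ell$ acts freely, and $\fM_p=\cC_\bd(z)/\mu_\ell$.\\[1ex]
By (\ref{period}), $z^{\bd_0}$ takes every $g$-th root of unity equally often as $p$ runs through the $\ell$ points. Hence $z$ is primitive for $\ell\varphi(g)/g$ of them. For $\be\in\Lambda_{\can}$ not proportional to $\bd$, the number
$$(z^\be)^\ell=\pm\prod_ip_i^{\ell e_i-\ell_\be d_i}$$
differs from $\pm1$ if the $p_i$ are general. So these primitive $z$ are $\can$-generic, and part (1) follows from Theorem \ref{main}(2). If $g=1$, this applies to all $\ell$ points. Then $\fM$ is finite, its virtual class is its fundamental class, and part (2) follows. If $\ell=1$, genericity is an empty condition, and part (3) follows from Theorem \ref{main}(3).

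\subsection{Application to point configurations}

We prove Theorem \ref{conic}. The $m$-subspace quiver has sources $i_1,\ldots,i_m$, each with one arrow to a sink $j$. For $\bd=\sum_ki_k+dj$, the canonical stability is symmetric, and $M_\bd^{\can}=M_{d,m}$ by \cite[Section 3.1]{RW2}.\\[1ex]
Write $P_k=(\xi_k,\xi_k^{-1})$, and let $\alpha$ and $\beta$ be the leading coefficients of $x$ and $y$. The differences $t_k-t_l$ are invertible on $Z$, since the $\xi_k$ are distinct. So $Z$ is defined by
$$x(t_k)=\xi_k,\qquad xy-1=\alpha\beta\prod_k(t-t_k).$$
The second equation determines $y$ from the other data. With $X_j=x/\alpha$ and $X_{i_k}=t-t_k$, these conditions are exactly (\ref{exch}) for
$$z_{i_k}=\xi_k/\alpha,\qquad z_j=(-1)^{m+1}\alpha\beta.$$
The equation $z^\bd=1$ becomes
\begin{equation}\label{xi}
\prod_k\xi_k=(-1)^{(m+1)d}\alpha^{m-d}\beta^{-d}.
\end{equation}
Rescaling $t$ by $\lambda$ multiplies $(\alpha,\beta)$ by $(\lambda^d,\lambda^{m-d})$. If $d$ and $m$ are coprime, this action is simply transitive on the solutions of (\ref{xi}). Thus $Z\simeq\cC_\bd(z)$, and part (1) follows from Theorem \ref{main}(3).\\[1ex]
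If $m=2d$, then (\ref{xi}) reads $\prod_k\xi_k=(-\alpha/\beta)^d$ and allows $d$ values of $\alpha/\beta$. Each of them contributes to $Z$ the quotient of a scheme $\cC_\bd(z)$ by $\mu_d$, which acts freely because the $t_k$ are distinct. Genericity of $z$ means that
\begin{equation}\label{xigen}
\prod_{k\in K}\xi_k\neq(-\alpha/\beta)^e\qquad\mbox{for }|K|=2e,\ 0<e<d,
\end{equation}
and this holds for general $\xi_k$. By Theorem \ref{main}(2), the length of $Z$ is then $\chi_{\mathrm{IC}}(M_{d,2d})$.\\[1ex]
It remains to move the points off the conic $\Gamma$ when $m=2d-1$ or $m=2d$. Let $\mathcal P$ be the variety of tuples $(x,y,t_1,\ldots,t_m)$ with $\deg x=d$, $\deg y\leq m-d$ and distinct $t_k$, up to affine reparametrization. It is smooth of dimension $2m$. The degree of the evaluation map $\mathcal P\to(\mathbb A^2)^m$ is $N_{d,0}((d),\emptyset)$ for $m=2d-1$, and $N_{d,0}(\emptyset,(d))$ for $m=2d$. Its fibre over $P=(P_1,\ldots,P_m)$ is $Z$, because $xy-1$ can only have $m$ roots if $\deg y=m-d$. It suffices to show that the evaluation map is proper near $P$. It is then finite and flat near $P$, so that its degree is the length of $Z$.\\[1ex]
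We embed $\mathcal P$ into $\overline M_{0,m+1}(\PP^2,d)$, with last marked point $t=\infty$. Let $f$ be a stable map in the closure of $\mathcal P$ which lies over $P$. We have to show that $f\in\mathcal P$. Let $H$ be the line at infinity. The preimage $f^{-1}(H)$ is connected. To see this, realize $f$ as the limit of a one-parameter family in $\mathcal P$, and resolve the total space. The pullback of $H$ is a multiple of the last section plus an effective divisor in the central fibre. A connected part $D$ of this divisor which avoids the section satisfies $D^2=f^*H\cdot D\geq0$, which is impossible for a divisor supported on a proper subcurve of a fibre.\\[1ex]
As the domain is a tree, a component which is not mapped into $H$ has at most one point over $H$. So no component maps onto $\Gamma$, which meets $H$ in two points. If the components mapped into $H$ have total degree $k$, B\'ezout's theorem gives $2(d-k)\geq m$, hence $k=0$. Thus $f^{-1}(H)$ is contracted to a point $p$, and all noncontracted components pass through $p$.\\[1ex]
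If $m=2d-1$, then $p=[1:0:0]$ lies on $\Gamma$. Only one of the $2d$ intersections with $\Gamma$ is not accounted for by the $P_k$, so there is only one noncontracted component. If $m=2d$, all intersections are accounted for, so $p\notin\Gamma$. Each noncontracted component is then a polynomial curve of some degree $e$ through exactly $2e$ of the $P_k$, and these subsets partition the $P_k$. Each component satisfies its own equation (\ref{xi}), with the common ratio $\alpha/\beta$ determined by $p$. The product of these equations is (\ref{xi}) for all $m$ points, and (\ref{xigen}) again leaves only one component.\\[1ex]
In both cases the marked points have distinct images, so stability excludes contracted components. Therefore $f\in\mathcal P$, and Theorem \ref{conic} is proved.

\end{document}
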